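\documentclass[reprint,amsmath,amssymb,aps,prb]{revtex4-2}
\usepackage{amsthm,enumitem}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cM}{\mathcal M}
\newcommand{\cE}{\mathcal E}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle#1|}
\begin{document}

\title{Time-averaged classical shadows reveal the microcanonical ensemble
after an arbitrarily weak static perturbation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Time-averaged classical shadows (TACS) were proposed as a way to learn
microcanonical phase diagrams from closed-system dynamics. The proposal
assumes that the time-averaged state is microcanonical, which can fail. We
prove that an arbitrarily weak perturbation suffices to make it true. Every
translation-invariant finite-range qubit Hamiltonian, in any dimension, has a
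static, translation-invariant, finite-range perturbation of local strength
$\eta$ under which the space- and time-averaged local marginals of every
homogeneous initial state are microcanonical to accuracy $\eps$. This holds
at all energy densities away from the spectral edges. A time
$\eta^{-1}\exp[O(\ln^2(1/\eps))]$ suffices, independent of the system size
and the Hamiltonian, and the number of shots is also independent of the size.
We further prove that for a Baire-generic translation-invariant Hamiltonian,
every translation-invariant stationary state is a mixture of equilibrium
states. Neither result assumes eigenstate thermalization. The perturbations
are many-body, and we do not bound their range.
\end{abstract}
\maketitle

\section{Introduction}

A quantum simulator can evolve a strongly correlated system far more easily
than it can cool one. It is therefore attractive to read thermodynamics off
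state trajectories. Gyawali, Ahmed, Aspling, Ellert-Beck and Lawler
\cite{tacs} proposed taking classical shadows \cite{hkp} at random times and
passing them to a diffusion map \cite{diffusion}. They showed that these
time-averaged classical shadows (TACS) represent the time-averaged density
matrix, or von Neumann ensemble. Numerically, they recovered the critical
region of a 20-qubit transverse field Ising chain.

For such data to be thermodynamic, the von Neumann ensemble must agree with
the microcanonical one after an accessible time. Reference \cite{tacs}
appeals here to typicality or to the eigenstate thermalization hypothesis
(ETH) \cite{deutsch,srednicki}. The agreement fails for the Ising chain
itself, which relaxes to a generalized Gibbs ensemble \cite{cef}. In general
it is undecidable \cite{undecidable}.

Several rigorous thermalization results are available. Some impose conditions
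on the energy distribution of the initial state \cite{muller,farrelly}.
Pilatowsky-Cameo and Choi \cite{pc} treat typical members of ensembles that
average to a high-temperature Gibbs state, and this was extended to all
temperatures in one dimension \cite{psbm}. These works assume nondegenerate
energy gaps, and the resulting time bounds are exponential in the volume.
Random perturbations produce thermalization, but act nonlocally on the whole
system \cite{bertoni,roos}. Shiraishi \cite{shiraishi} treats all
computational basis states of an XX chain with a size-dependent perturbation.
Clifford automata are known to drive many states to infinite temperature
\cite{kapustin}. In infinite volume, Jak\v{s}i\'c, Pillet and Szczepanek
\cite{jps} derive thermalization from two hypotheses: that the steady states
are equilibrium states of some finite-range interaction, and that energy is
the only finite-range conserved quantity.

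Here we show that every translation-invariant finite-range Hamiltonian is
arbitrarily close to another whose TACS data are microcanonical to any given
accuracy (Theorem~\ref{thm:main}). The result covers every homogeneous
initial state and holds at low temperatures and at phase transitions. The
perturbation, the time and the number of shots do not depend on the system
size. We then show that generic Hamiltonians have no nonthermal
translation-invariant stationary states (Theorem~\ref{thm:generic}). This is
the lattice form of the ergodicity assumption used to derive quantum
hydrodynamics \cite{ny}, whose classical analogue was proved in the presence
of noise \cite{ffl}. We know of no earlier proof that any quantum lattice
Hamiltonian satisfies it.

The perturbation moves a block from a nonthermal macrostate into one of higher
entropy at the same energy, and writes a marker pattern into the block. The
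markers make translates of this operation nearly orthogonal. As for free
operators \cite{haagerup}, $v$ overlapping terms then have norm of order
$\sqrt v$. A positive commutator estimate in the spirit of Mourre
\cite{mourre} excludes nonthermal stationary states. The idea of perturbing
toward thermalization is due to Deutsch \cite{deutsch}, and Baire-generic
ergodicity goes back to Oxtoby and Ulam \cite{ou}.

\section{Von Neumann's Ensemble on a Lattice}

We place a qubit on each site of $\mathbb Z^d$ and write $\tau_x$ for
translations and $|x|$ for the maximum norm. A \emph{finite-range
Hamiltonian} is a formal sum $H=\sum_x\tau_xh$ with $h$ local, Hermitian and
traceless. Its Heisenberg evolution is $\alpha_t^H$, or simply $\alpha_t$.
Its local strength is
\begin{equation}
 \|H\|_*=\max_{P\in\{X,Y,Z\}}\|[H,P_0]\|,
\end{equation}
a version of the Lipschitz constant of Ref.~\cite{dpt}. Let $\mathcal H$ be
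the completion of the finite-range Hamiltonians in this norm.

On a cube $\Lambda$ of $n=L^d$ sites, $H_\Lambda$ is the sum of the Pauli
terms of $H$ that fit in $\Lambda$. Depolarizing one site at a time gives
$\|H_\Lambda\|\le n\|H\|_*$. The Leibniz rule gives
$\|[H,g]\|\le C_g\|H\|_*$ for local $g$. Thus $H_\Lambda$ and $[H,g]$ extend
continuously to $\mathcal H$.

The letter $\nu$ always denotes a translation-invariant state of the infinite
lattice. Its energy density $e_H(\nu)=\nu(h)$ obeys $|e_H|\le\|H\|_*$ and
ranges over an interval $[e_-,e_+]$. Its entropy density
$s(\nu)\in[0,\ln2]$ is affine and upper semicontinuous \cite{br}.
Finite-range dynamics conserves both \cite{lanford,jpt}. The function
$s_H(e)=\max\{s(\nu):e_H(\nu)=e\}$ is concave and continuous, and
\begin{equation}
 \cM^H_\eps(e)=\{\nu:|e_H(\nu)-e|\le\eps,\ s(\nu)\ge s_H(e)-\eps\}
\end{equation}
is convex and compact. As $\eps\to0$ it shrinks to the set $\cM_0^H(e)$ of
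\emph{microcanonical states}. For $e_-<e<e_+$, the Gibbs variational
principle identifies these with the thermal equilibrium states of energy
density $e$. There are several when phases coexist.

Let a state $\rho(t)$ on $\Lambda$ evolve under $H_\Lambda$, and extend it by
the maximally mixed state outside. Put
$\langle c\rangle_t=n^{-1}\sum_{x\in\Lambda}\Tr[\rho(t)\tau_xc]$. The
spatially averaged marginal $\omega_\Delta^T$ of the von Neumann ensemble on
a finite window $\Delta$ is defined by
\begin{equation}
 \Tr(\omega_\Delta^Ta)=\frac1T\int_0^T\langle a\rangle_t\,dt .
\end{equation}
For Hermitian quasi-local $c$ and local $g$, as $L\to\infty$,
\begin{equation}\label{eq:finite}
\begin{gathered}
 \langle c\rangle_t\le\max_\nu\nu(c)+o(1),\\
 \tfrac{d}{dt}\langle g\rangle_t=\langle i[H,g]\rangle_t+o(1),
\end{gathered}
\end{equation}
uniformly in the state. The first relation holds because limit points of
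spatial averages are translation invariant. In the second, only translates of
$g$ that leave $\Lambda$ contribute to the error.

For finite-range $H$ let $h_R=R^{-d}\sum_{x\in[0,R)^d}\tau_xh$. Fix a
constant $c_0$. An initial state is \emph{homogeneous with energy density}
$e_0$ if
\begin{equation}\label{eq:hom}
 \langle(h_R-e_0)^2\rangle_0\le c_0/R\quad\text{for all }R\le\sqrt L .
\end{equation}
For suitable $c_0$ this includes all uniform product states and the outputs
of circuits of bounded depth, range and period. It also includes the GHZ
state of Ref.~\cite{tacs} when $H$ is spin-flip symmetric.

\section{Trajectory Data}\label{sec:data}

\subsection{Time-Averaged Classical Shadows}

In one shot we evolve for a uniformly random $t\in[0,T]$ and measure each
qubit in a random Pauli basis. The outcomes $\ket{s_x}$ give the unbiased
estimator $\bigotimes_x(3\ket{s_x}\bra{s_x}-1)$ of the von Neumann ensemble
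\cite{hkp,tacs}. For a Pauli string $P$ of weight at most $w$ in $\Delta$,
averaging over translates estimates $\Tr(\omega^T_\Delta P)$ by a number in
$[-3^w,3^w]$. Take $p$ such strings at each of $J$ points of a phase diagram.
By Hoeffding's inequality,
\begin{equation}\label{eq:shots}
 N\ge2\cdot9^w\eps^{-2}\ln(2pJ/\delta)
\end{equation}
shots per point give every feature within $\eps$, with probability at least
$1-\delta$.

\subsection{Machine Learning Method: Diffusion Maps}

Clip the features to obtain vectors $f_j\in[-1,1]^p$. We use the kernel
$k_{jl}=\exp(-\|f_j-f_l\|_2^2/p)$, with row sums $k_j$. The diffusion
coordinates come from the eigenvectors of the \emph{diffusion matrix}
$k_{jl}/\sqrt{k_jk_l}$. An error $2\eps$ in each feature changes $k_{jl}$ by
a factor within $e^{\pm16\eps}$, and each entry of the diffusion matrix by a
factor within $e^{\pm32\eps}$. This matrix has nonnegative entries and norm
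one, so it changes by at most $e^{32\eps}-1$ in norm. It remains to determine
which state the features describe.

\section{Microcanonical Dynamics of Finite-Range Hamiltonians}

\begin{theorem}\label{thm:main}
There is a constant $C_d$, depending only on $d$, with the following
property. Fix a finite-range $H$, a finite window $\Delta$, and numbers
$c_0,\eta>0$, $0<\eps\le1/2$ and
\begin{equation}\label{eq:time}
 T\ge\eta^{-1}\exp[C_d\ln^2(1/\eps)].
\end{equation}
Then there is a finite-range, translation-invariant $W$ with
$\|W\|_*\le\eta$ such that evolution under $H+W$ gives
\begin{equation}
 \min_{\nu\in\cM^H_\eps(e_0)}\|\omega_\Delta^T-\nu_\Delta\|_1\le\eps
\end{equation}
for all large $L$, all $e_0\in[e_-+\eps,e_+-\eps]$ and all homogeneous
initial states with energy density $e_0$. The same holds for evolution under
any $H'$ in a neighborhood of $H+W$ in $\mathcal H$.
\end{theorem}

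The target is the microcanonical ensemble of the \emph{original} $H$, and one
$W$ serves all energies. Section~\ref{sec:data} now gives a learning
guarantee.

\begin{corollary}
At each of $J$ points $(H,e_0)$ of a phase diagram, collect TACS data in the
setting of Theorem~\ref{thm:main}, with $N$ as in Eq.~\eqref{eq:shots}. With
probability at least $1-\delta$, each feature vector is within $2\eps$, in
every coordinate, of that of a state in $\cM^H_\eps(e_0)$. The diffusion
matrix is then within $e^{32\eps}-1$ of the one built from those states.
\end{corollary}

The factor $1/\eta$ in Eq.~\eqref{eq:time} is optimal. For $H=\sum_xZ_x$ and
a N\'eel state, the nearest-neighbor $ZZ$ correlation starts at $-1$ and
changes at a rate of at most $2\eta$. Its microcanonical value is $0$.

\subsection{One Perturbation Step}

The following lemma, proved in the appendices, lowers the largest time
average of a nonthermal observable by a fixed fraction. It also nearly
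conserves a chosen density $q$.

\begin{lemma}\label{lem:step}
Let $H$ have finite range, let $\eta,\gamma>0$, and put
$t_0=64\cdot5^d/\eta$. Let $\mathcal B$ and $\mathcal G$ be finite sets of
local Hermitian operators, let $q$ be another such operator, and suppose
$\lambda=\max_{b\in\mathcal B,\nu}\nu(b)>0$. Call $\nu$ \emph{high} if
$\nu(\alpha_tb)>\lambda/4$ for some $b\in\mathcal B$ and $|t|\le t_0$, and
\emph{low} otherwise. Assume:
\begin{enumerate}[label=(\alph*)]
\item $|\nu(\alpha_tq-q)|\le\gamma$ for all $\nu$ and $|t|\le t_0$.
\item Every high $\nu$ has $e_-<e_H(\nu)<e_+$ and has a low partner $\nu'$
with $e_H(\nu')=e_H(\nu)$, $s(\nu')>s(\nu)$ and
$|\nu'(q)-\nu(q)|\le\gamma$.
\end{enumerate}
Then there is a finite-range $W$, with $\|W\|_*\le\eta$ and $\sup|e_W|$ as
small as we wish, such that for all $\nu$, $g\in\mathcal G$ and
$b\in\mathcal B$,
\begin{gather}
 |\nu([W,q])|\le\eta\gamma,\qquad|\nu([W,g])|\le\eta\|g\|,\label{eq:gentle}\\
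 \frac1{t_0}\int_0^{t_0}\nu(\alpha^{H+W}_tb)\,dt\le(1-c_d)\lambda,
 \label{eq:descent}
\end{gather}
where $c_d=8^{-d-1}$.
\end{lemma}

\subsection{Proof of Theorem~\ref{thm:main}}

We prove the distance bound with $6\eps$ in place of $\eps$; rescaling $\eps$
then gives the theorem. Choose $\zeta<\eps/8$ so that $s_H$ changes by less
than $\eps/8$ over energy differences up to $4\zeta$. Let $e$ range over a
finite $(\zeta\sqrt\eps/4)$-net of $[e_-+\eps,e_+-\eps]$. Let $a$ range over
a finite $\eps$-net of the Hermitian contractions on $\Delta$. Put
\begin{equation*}
 a_e=\max_{\nu\in\cM^H_{\eps/2}(e)}\nu(a),\quad y_e=(h_R-e)^2,\quad q=h_R^2 .
\end{equation*}
We fix the strengths and times before choosing $R$:
\begin{equation*}
 T_0=\frac1\eta,\quad\eta_{k+1}=\frac{c_d\eps}{8T_k},\quad
 T_{k+1}=\frac{64\cdot5^d}{\eta_{k+1}} .
\end{equation*}
Then $\sum_k\eta_k\le\eta$. We write $o_R(1)$ for bounds that vanish as
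$R\to\infty$ with these choices fixed.

We build $H_k=H+W_1+\dots+W_k$ inductively, keeping
\begin{equation}\label{eq:induct}
 \sup|e_{H_k}-e_H|<1/R,\qquad\sup_\nu|\nu([H_k,q])|=o_R(1).
\end{equation}
This holds for $k=0$ because $\|[H,h_R]\|=O(1/R)$. Since
$\nu(y_e)=\nu(q)-2e\,e_H(\nu)+e^2$, it implies that $\nu(y_e)$ changes by
$o_R(1)$ during any fixed time. Let $\bar a_k$ be the average of
$\alpha_t^{H_k}a$ over $[0,T_k]$, and define
\begin{equation}
 \lambda_k=\max_{a,e,\nu}\nu(\bar a_k-a_e-2\zeta^{-2}y_e)\le2 .
\end{equation}
We have $\bar a_k=a+i[H_k,g]$ with
$g=\int_0^{T_k}(1-t/T_k)\alpha^{H_k}_ta\,dt$. The Lieb--Robinson bound
\cite{lr} gives a local Hermitian $g_a$, with $\|g_a\|\le T_k$, for which
this identity holds within $1/R$. Suppose $\lambda_k\ge\eps$. We apply
Lemma~\ref{lem:step} to $H_k$, with strength $\eta_{k+1}$, with
$\mathcal G=\{g_a\}$, and with $\mathcal B$ consisting of
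\begin{equation}\label{eq:b}
 b_{a,e}=a+i[H_k,g_a]-a_e-2\zeta^{-2}y_e .
\end{equation}
Assumption (a) holds with $\gamma=o_R(1)$.

To check (b), let $\nu$ be high because of $b_{a,e}$. For large $R$ this
forces $\nu(y_e)\le\zeta^2$, so $|e_H(\nu)-e|\le\zeta$ and the energy is
interior. It also forces the expectation of $a$ above $a_e$ somewhere on the
orbit of $\nu$. That orbit therefore leaves $\cM^H_{\eps/2}(e)$. Its energy
stays within $\zeta+2/R$ of $e$ and its entropy is constant, so
\begin{equation}
 s(\nu)<s_H(e)-\eps/2 .
\end{equation}

To build the partner, mix microcanonical states of energies $e\pm3\zeta$.
Restrict the mixture to a large fixed cube, tile the lattice with copies, and
average over translations. Varying the mixture gives a state $\mu_{e'}$ of
each energy $e'\in[e-2\zeta,e+2\zeta]$. It has entropy at least
$s_H(e)-\eps/8$, and $\mu_{e'}(y_{e'})=o_R(1)$ uniformly, because the tiles
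are independent.

Put $\zeta'=\nu(y_e)^{1/2}+2/R$. By Eq.~\eqref{eq:induct}, some mixture
$\nu'$ of the two states $\mu_{e\pm\zeta'}$ has the same $H_k$ energy as
$\nu$. It has larger entropy. Also $\nu'(y_e)=\nu(y_e)+o_R(1)$, and hence
$\nu'(q)=\nu(q)+o_R(1)$. To see that $\nu'$ is low, take any net energy
$e''$. If $|e_H(\nu')-e''|\ge\zeta$, the last term in Eq.~\eqref{eq:b}
contributes at most $-2+o_R(1)$. Otherwise the whole orbit of $\nu'$ lies in
$\cM^H_{\eps/2}(e'')$. In both cases every $b_{a,e''}$ has expectation at
most $o_R(1)$ for $|t|\le T_{k+1}$.

The lemma supplies $W_{k+1}$, and Eq.~\eqref{eq:induct} persists. Write
$[H_k,g_a]=[H_{k+1},g_a]-[W_{k+1},g_a]$. Its average over $[0,T_{k+1}]$ under
the new dynamics has modulus at most
$2T_k/T_{k+1}+\eta_{k+1}T_k\le c_d\eps/4$. Equation \eqref{eq:descent} thus
gives, for large $R$,
\begin{equation}
 \lambda_{k+1}\le(1-c_d/2)\lambda_k .
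\end{equation}
We reach $\lambda_k<\eps$ within $1+2c_d^{-1}\ln(2/\eps)$ steps, a bound
independent of $R$. For a suitable $C_d$, Eq.~\eqref{eq:time} ensures
$T\ge2T_k/\eps$.

Finally, evolve under an $H'$ so close to $H_k$ that $\|H'-H_k\|_*$,
$\|[H'-H_k,q]\|$ and all $\|[H'-H_k,g_a]\|$ are below $1/R$. Take $R$ large
and then $L$ large. By Eqs.~\eqref{eq:finite} and \eqref{eq:induct},
$\langle q\rangle_t$ changes by $o_R(1)$ on $[0,T]$. So does
$\langle h_R\rangle_t$, because $H'_\Lambda$ is conserved and
$\|H'_\Lambda-H_\Lambda\|\le3n/R$. For the net point $e$ nearest $e_0$,
Eq.~\eqref{eq:hom} then gives $2\zeta^{-2}\langle y_e\rangle_t\le\eps$.

Average the bound $\langle b_{a,e}\rangle_t\le\eps+o_R(1)$ over $[0,T]$. The
commutator contributes at most $2T_k/T+o_R(1)$, so
$\Tr(\omega_\Delta^Ta)\le a_e+4\eps$. With $6\eps$, this extends from the net
to all Hermitian contractions. By the minimax theorem, $\omega_\Delta^T$ is
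within $6\eps$ of the marginal of a state in
$\cM^H_{\eps/2}(e)\subset\cM_\eps^H(e_0)$. \hfill$\square$

\section{Microcanonical Dynamics of Generic Hamiltonians}

Call $\nu$ \emph{stationary} if $\nu([H,g])=0$ for all local $g$. Call it an
\emph{equilibrium state} if it is microcanonical or has energy $e_\pm$. The
latter are the ground states of $\mp H$.

\begin{theorem}\label{thm:generic}
Every $H$ in a dense $G_\delta$ subset of $\mathcal H$ has the following
properties.
\begin{enumerate}[label=(\roman*)]
\item Every stationary $\nu$ is a mixture of equilibrium states. If it is
ergodic under translations, it is itself an equilibrium state.
\item Given $\Delta$ and $\eps$, for all sufficiently large $T$ and $L$ and
\emph{every} initial state, $\omega^T_\Delta$ is within $\eps$ of the
marginal of such a mixture. This includes every eigenstate of $H_\Lambda$.
\item Given $\Delta$ and $\eps$, there is a $T$ for which the following holds
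for all large $L$. From any uniform product state of energy density
$e_0\in[e_-+\eps,e_+-\eps]$, $\omega^T_\Delta$ is within $\eps$ of the
marginal of a microcanonical state whose energy density is within $\eps$ of
$e_0$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\cE_\delta(H)$ consist of the states with
$s(\nu)\ge s_H(e_H(\nu))-\delta$ or with energy within $\delta$ of $e_\pm$.
These compact sets decrease to the set $\cE_0(H)$ of equilibrium states. At
distance at least $\delta$ from $e_\pm$, the slopes of the concave function
$s_H$ have modulus at most $(\ln2)/\delta$. Hence, for $\delta\le1/2$,
\begin{equation}\label{eq:incl}
 \|H-H'\|_*\le\delta^2/2\ \Longrightarrow\
 \cE_\delta(H)\subset\cE_{2\delta}(H').
\end{equation}

Fix a local Hermitian contraction $a$, a finite-range $H$ and
$\eta\le\delta^2/4$. Repeat the iteration above with $\eps=\delta$, with
$q=y_e=0$, and with $a_e$ replaced by
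$a_*=\max_{\nu\in\cE_{2\delta}(H)}\nu(a)$. The set $\cE_0(H_k)$ is invariant
under $\alpha^{H_k}$ and lies in $\cE_{2\delta}(H)$, so its members are low.
A high state is thus not in $\cE_0(H_k)$, and a microcanonical state of $H_k$
with the same energy is a partner. This verifies (b).

The iteration ends with $\nu(a+i[H_k,g_a])<a_*+2\delta$ for all $\nu$. By
compactness, this persists when $H_k$ is replaced by any nearby $H'$. With
Eq.~\eqref{eq:incl}, the stationary states of $H'$ satisfy
\begin{equation}
 \nu(a)<\max_{\nu'\in\cE_{4\delta}(H')}\nu'(a)+2\delta .
\end{equation}
Since $H$ and $\eta$ were arbitrary, this holds on an open dense set of $H'$.
Intersect these sets over countably many $\delta\to0$ and a countable dense
set of $a$. By Baire's theorem the intersection is dense. On it, the
Hahn--Banach theorem places every stationary state in the closed convex hull
of the compact set $\cE_0$. Ergodic states are extreme points, so by Milman's
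theorem the stationary ones lie in $\cE_0$. This proves (i).

By Eq.~\eqref{eq:finite}, every limit point of space- and time-averaged
states with $T,L\to\infty$ is stationary. This proves (ii).

For (iii), apply Theorem~\ref{thm:main} with accuracy $\delta$ and
$\eta\le\delta^2/4$. For a uniform product state with energies $e_0$ and
$e_0'$ under $H$ and $H'$, the slope bound gives
$\cM^H_\delta(e_0)\subset\cM^{H'}_{2\delta}(e_0')$. So on an open dense set
of $H'$, some $T$ brings all such states with $e_0'$ at least $2\delta$ from
the edges within $\delta$ of $\cM^{H'}_{2\delta}(e'_0)$ on $\Delta$.
Intersect over $\Delta$ and $\delta\to0$. As $\delta\to0$, every limit point
of members of these sets is microcanonical at the limiting energy, so
compactness gives (iii).
\end{proof}

\section{Outlook}

We have shown that the following procedure yields microcanonical data for any
translation-invariant finite-range qubit model:
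\begin{enumerate}[label=(\roman*)]
\item prepare a homogeneous state of the desired energy,
\item evolve it under a weakly perturbed static Hamiltonian for a random time
that does not grow with $L$,
\item take classical shadows and average over translations, and
\item apply a diffusion map to the resulting features.
\end{enumerate}

The resource we do not control is the perturbation. Its range, its circuit
complexity and the size $L$ beyond which the theorems apply are finite but
not estimated, so we claim no quantum advantage. Because $\|\cdot\|_*$ does
not penalize range, genericity among nearest-neighbor or exponentially
decaying interactions remains open. We control the space-time averages that
TACS measures, and, unlike Ref.~\cite{pc}, not the fluctuations around them.
We obtain a single energy density at the selected time $T$, while the
statement for all large times allows mixtures of temperatures. A natural next
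question is whether few-body perturbations can play the role of the markers.

\appendix

\section{Macroscopic observables}\label{app:macro}

Let $B=[0,\ell)^d$ with $\ell$ even, $v=\ell^d$ and
$D=\lceil\ln^2\ell\rceil$. In the appendices $\ell\to\infty$ with all data of
Lemma~\ref{lem:step} fixed, and constants may depend on those data.
\emph{Negligible} means smaller than every inverse power of $\ell$.

For $|t|\le t_0$, the Lieb--Robinson bound \cite{lr} lets us compute
$\alpha_tA$ using only the terms of $H$ within distance $D$ of the support of
$A$. The error is $O(|\mathrm{supp}\,A|e^{-D}\|A\|)$, which is negligible in
all uses below. Where $e^{iHt}$ appears, $H$ is restricted to a large finite
volume, and the estimates are uniform in that volume.

\emph{Block averages.} For local $c$, let $M_c$ be $v^{-1}$ times the sum of
the translates of $c$ contained in $B$. Call an operator \emph{sparse} if it
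is a sum of terms, each acting on $O(1)$ sites, whose norms add up to $O(1)$.
Polynomials in block averages are sparse, and sparse $A$ satisfy
$\|[H,A]\|=O(1)$.

Block averages commute up to $O(1/v)$. Modulo sequences that tend to zero in
norm, they therefore generate a commutative $C^*$-algebra \cite{rw}. Each of
its characters, evaluated on $M_c$ as a function of $c$, is a
translation-invariant state. This gives the \emph{classical calculus}: an
inequality between continuous functions of block averages holds up to $o(1)$
if it holds with $M_c$ replaced by $\nu(c)$ for every $\nu$. By
quasi-locality it also applies to $\alpha_tM_c$, which is replaced by
$\nu(\alpha_tc)$, uniformly for $|t|\le t_0$.

A state on a box can be \emph{periodized} by tiling the lattice with it and
averaging over translations. This preserves the entropy per site and changes
sums of local terms by a surface term. In particular, the sum of the
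translates of a Hermitian $c$ in a box is at most the volume times
$\max_\nu\nu(c)$, plus a surface term.

\emph{Energy windows.} For Hermitian $E$ and integers $j$ and $m\ge2$, put
$\chi_j(E)=m^{-1/2}\mathbf 1[j\le E<j+m]$. Then $\sum_j\chi_j^2=1$. The map
$A\mapsto\sum_j\chi_jA\chi_j$ averages
$e^{it\lfloor E\rfloor}Ae^{-it\lfloor E\rfloor}$ against the Fej\'er kernel,
whose first absolute moment is $O(\ln m/m)$. For $\|A\|=O(1)$, therefore,
\begin{equation}\label{eq:fejer}
 \Big\|\sum_j\chi_jA\chi_j-A\Big\|
 =O\Big((1+\|[E,A]\|)\frac{\ln m}{m}\Big).
\end{equation}
The \emph{column norm} of a family $(A_j)$ is
$\|\sum_jA_j^\dagger A_j\|^{1/2}$. Expanding the square shows that the
squared column norm of $([\chi_j,A])_j$ obeys the same bound. We also use
that $\|\sum_jA_j^\dagger C_jA_j'\|$ is at most $\max_j\|C_j\|$ times the
product of the two column norms.

\emph{Orthogonal translates.} Suppose
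$\sum_{0<|y|\le\ell/2}\|A^\dagger\tau_yA\|=o(1)$. For a cube $Q$ of side
$\ell/2$, expanding the square gives
\begin{equation}\label{eq:sqrt}
\begin{gathered}
 \Big\|\sum_{x\in Q}\tau_xA\Big\|\le(\|A\|+o(1))\sqrt{v/2^d},\\
 |\nu(A)|\le(\|A\|+o(1))\sqrt{2^d/v}.
\end{gathered}
\end{equation}
The second line follows from the first by translation invariance.

\section{The commutator estimate}

For $b\in\mathcal B$ put $X_b=1-M_b/\lambda$, so that $X_b\ge-o(1)$. Let
$\theta(x)=\min\{1,\max\{0,1-2x\}\}$. Appendix~\ref{app:S} proves the
following.

\begin{lemma}\label{lem:S}
Under the assumptions of Lemma~\ref{lem:step}, there are $\kappa\in(0,1/10)$
and operators $S$, supported within $O(D)$ of $B$, with the following
properties. We write $S_y=\tau_yS$.
\begin{enumerate}[label=(S\arabic*)]
\item $1-2X_b-o(1)\le S^\dagger S\le1+o(1)$.
\item $\|\theta(X_b)S\|=o(1)$.
\item $\|[M_q,S]\|\le4\gamma+o(1)$.
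\item There are $\epsilon_y$ with
$\sum_{0<|y|\le\ell}\sqrt{\epsilon_y}=o(1)$ such that
$\|S^\dagger AS_y\|\le\epsilon_y\|A\|$ in two cases. In the first,
$0<|y|\le\ell-\sqrt\ell$ and $A$ acts on $O(1)$ sites. In the second,
$0<|y|\le\kappa^2\ell/2$ and $A$ acts trivially on the middle cube
$[\ell/4,3\ell/4]^d$.
\item $|\nu([H,S])|\le(\pi/t_0+o(1))\sqrt{2^d/v}$ for all $\nu$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:step}]
Put $\eta'=\eta/(4\cdot3^d)$ and, up to its trace,
\begin{equation}
 W=\frac{\eta'}{\sqrt v}\sum_x(S_x+S_x^\dagger).
\end{equation}
Group the positions $x$ into cubes of side $\ell/2$. By Eq.~\eqref{eq:sqrt},
each group has norm at most $(2+o(1))2^{-d/2}\eta'$. At most $4^d$ groups
touch a site, so their norms add up to at most $\eta/2$. Hence
$\|W\|_*\le\eta$. Equation \eqref{eq:sqrt} also gives $\sup|e_W|=O(1/v)$.

For local Hermitian $c$, translation invariance gives
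$\nu([W,c])=\eta'\sqrt v\,\nu([S+S^\dagger,U])$. Here $U=M_c+o(1)$ is
$v^{-1}$ times the sum of the translates of $c$ that meet a cube of side
$\ell+O(D)$ supporting $S$. Since $U$ is sparse, (S4) lets us apply
Eq.~\eqref{eq:sqrt} to $[U,S]$:
\begin{equation*}
 |\nu([W,c])|\le0.24\,\eta\,\|[M_c,S]\|+o(1).
\end{equation*}
With (S1) and (S3), this proves Eq.~\eqref{eq:gentle}.

Now fix $\nu$ and $b$, and put $\xi=1-\nu(b)/\lambda\ge0$. The terms $y$ and
$-y$ cancel in $\sum_y\nu([S_y,S])$. Therefore
\begin{equation}\label{eq:comm}
 \frac{\sqrt v}{\eta'}\nu([W,S])
 =\!\!\sum_{|y|\le\ell+O(D)}\!\!
 \big[\nu(S_y^\dagger S)-\nu(SS_y^\dagger)\big].
\end{equation}

\emph{The terms $\nu(S_y^\dagger S)$.} The term $y=0$ is at least
$1-2\xi-o(1)$. Those with $0<|y|\le\ell-\sqrt\ell$ sum to $o(1)$. For each of
the $o(v)$ remaining $y$, consider $A_x=S_{x+y}^\dagger S_x$ with $x$ in a
cube of side $\kappa^2\ell/2$. In both $A_x^\dagger A_{x'}$ and
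$A_xA_{x'}^\dagger$, the two inner factors avoid the middle cube of the
leftmost factor. By (S4), these products have norm $O(\epsilon_{x'-x})$ for
$x\ne x'$. The Cotlar--Stein lemma \cite{stein} bounds $\|\sum_xA_x\|$ by the
larger of $\max_x\sum_{x'}\|A_x^\dagger A_{x'}\|^{1/2}$ and
$\max_x\sum_{x'}\|A_xA_{x'}^\dagger\|^{1/2}$, which is $O(1)$. Thus
$\nu(S_y^\dagger S)=O(1/v)$, and these terms also sum to $o(1)$.

\emph{The terms $\nu(SS_y^\dagger)$.} Each has modulus at most
$\nu(SS^\dagger)$ by Cauchy--Schwarz. Let
\begin{equation*}
 \hat X=\frac1v\sum_{x\in[0,2\ell)^d}\tau_x(1-b/\lambda),
 \qquad Q=[0,\ell/2)^d .
\end{equation*}
For $x\in Q$, the complement of $B+x$ in $[0,2\ell)^d$ is a union of at most
$3^d$ boxes. Periodization gives $\hat X\ge\tau_xX_b-o(1)$. These two
operators commute asymptotically and $\theta$ is nonincreasing, so (S2) gives
$\|\theta(\hat X)S_x\|=o(1)$ uniformly in $x$.

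Form the row operator $\mathbf S=(S_x)_{x\in Q}$. By (S4) and the Schur test,
the off-diagonal part of $\mathbf S^\dagger A\mathbf S$ has norm $o(1)$ for
sparse $A$. Taking $A=1$ gives $\|\mathbf S\|\le1+o(1)$. Approximating
$\theta^2$ by polynomials gives $\|\theta(\hat X)\mathbf S\|=o(1)$. Hence
\begin{align*}
 2^{-d}v\,\nu(SS^\dagger)&=\nu(\mathbf S\mathbf S^\dagger)
 \le\nu\big((1-\theta(\hat X))^2\big)+o(1)\\
 &\le2\nu(\hat X)+o(1)=2^{d+1}\xi+o(1).
\end{align*}
There are $(2^d+o(1))v$ terms, so they total at most $2^{3d+1}\xi+o(1)$ in
modulus.

By (S5), $(\sqrt v/\eta')|\nu([H,S])|\le1/5$. Let
$g_*=\sqrt v\,(S-S^\dagger)/(2i\eta')$. Taking real parts in
Eq.~\eqref{eq:comm} gives, for large $\ell$ and all $\nu$,
\begin{equation}
 \nu(i[H+W,g_*])\ge\tfrac34-2^{3d+2}\big(1-\nu(b)/\lambda\big).
\end{equation}
Equation \eqref{eq:sqrt} gives $|\nu(g_*)|\le t_0/8$. Along an orbit of $H+W$
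the left side is a time derivative, so its average over $[0,t_0]$ is at most
$1/4$. This proves Eq.~\eqref{eq:descent}.
\end{proof}

\section{Construction of the transfer operator}\label{app:S}

We now prove Lemma~\ref{lem:S}. A high state exists and has interior energy,
so $H\ne0$.

\subsection{Input Subspaces}

Choose a finite list $\mathbf c$ of local Hermitian operators that contains
$h$ and $q$ and approximates every $\alpha_tb$, for $b\in\mathcal B$ and
$|t|\le t_0$, within $\lambda/100$. Let $\mathbf M$ be the list of their
block averages. We use the Euclidean norm for such lists. The function
$\hat s(z)=\max\{s(\nu):\nu(\mathbf c)=z\}$ is upper semicontinuous. Let
$\mathcal Z$ be the compact set of values $\nu(\mathbf c)$ of states with
$\nu(\alpha_tb)\ge\lambda/2$ for some such $b$ and $t$. Put
$r=\min\{\gamma/4,\lambda/100\}$.

For $z\in\mathcal Z$, a state attaining $\hat s(z)$ is high and so has a
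partner $\nu'_z$. Mix $\nu_z'$ with small amounts of states of energy
$e_\pm$. This gives a continuous family of states whose values of $\mathbf c$
are within $r$ of $\nu_z'(\mathbf c)$ and whose entropies exceed
$\hat s(z)+2\delta_z$, for some $\delta_z>0$. Choose $r_z\le r$ so that this
family attains every energy within $4r_z$ of $\nu_z'(h)$, and so that
$\hat s\le\hat s(z)+\delta_z$ within distance $2r_z$ of $z$. Cover
$\mathcal Z$ by finitely many balls with centers $z_i$ and radii
$r_i=r_{z_i}$. Write $\delta_i$, $\nu'_i$ and $e_i=\nu_i'(h)$ accordingly.

Let $Y_i=\sum_k(M_k-z_{i,k})^2$ and $P_i=\mathbf 1[Y_i\le4r_i^2]$.
Periodizing $P_i/\Tr P_i$ and using upper semicontinuity gives
\begin{equation}\label{eq:rank}
 \operatorname{rank}P_i\le\exp\{v[\hat s(z_i)+\delta_i+o(1)]\}.
\end{equation}
Take smooth functions $\vartheta_i$ equal to $\pi/2$ on $[0,r_i^2]$ and to
$0$ beyond $4r_i^2$, and set
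\begin{equation*}
 G_i=\sin\vartheta_i(Y_i)\cos\vartheta_{i-1}(Y_{i-1})\cdots
 \cos\vartheta_1(Y_1).
\end{equation*}
Then $P_iG_i=G_i$ and $\|[H,G_i]\|=O(1)$. By telescoping and the classical
calculus,
\begin{equation}\label{eq:partition}
 \sum_iG_i^\dagger G_i=\Phi(\mathbf M)+o(1),
\end{equation}
where $\Phi$ is continuous, $0\le\Phi\le1$, and $\Phi=1$ on $\mathcal Z$.

A \emph{label} is a pair $\beta=(i,j)$ with $j$ an integer and
$|j/v-e_i|\le3r_i$. There are $O(v)$ labels.

\subsection{Markers}

Let $r_0$ exceed the range of $h$. The \emph{outer layer} consists of the
sites of $B$ within $r_0$ of its complement. The \emph{marker region} $F_*$
consists of the other sites of $B$ that satisfy $x_1<\kappa\ell$, or
$x_1\ge(1-\kappa)\ell$, or $(x_1\bmod\kappa\ell/2)<\kappa^2\ell$. It thus has
two end slabs and a comb of thin teeth. The small constant $\kappa$ is fixed
in the next subsection. The \emph{frame} $F$ is the union of $F_*$ and the
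outer layer, and $|F|\le(4\kappa+o(1))v$.

If $|y|\le\ell-\sqrt\ell$, then $F_*\cap(F_*+y)$ contains a cube of side
$\sqrt\ell/2$. Indeed, for $y_1\ge0$, the lower end slab of $B+y$ either
covers the width of a tooth of $B$ or begins inside the upper end slab of
$B$. If $|y|\le\kappa^2\ell/2$, the intersection contains a cube of side
$\kappa^2\ell/4$ inside the middle cube.

For each label choose a product state $\phi_\beta$ on $F$. It is $\ket0$ on
the outer layer. On each site of $F_*$ it is one of the six Pauli
eigenstates, chosen uniformly and independently for all sites and labels. We
need two properties of this choice.

First, let $\sigma_\beta^2=O(v)$ be the variance in $\phi_\beta$ of the sum
$H_F$ of the terms of $H$ inside $F$. It is at least
$\sum_x|\bra{\phi_\beta^x}H_F\ket{\phi_\beta}|^2$, where $\phi^x_\beta$ has
site $x$ flipped to the orthogonal state. Deep in $F_*$, the summands are
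bounded, identically distributed and finitely dependent. Their mean is $2/3$
of the mean square field exerted on $x$ by its neighbors, which is positive
since $H\ne0$. By Hoeffding's inequality, $\sigma_\beta^2\ge cv$ for all
labels with probability $1-o(1)$, for some $c>0$.

For the second property, use the normalized trace to define
\begin{equation}
 C(y,u)=\frac13\sum_{P=X,Y,Z}\operatorname{tr}[\alpha_u(P_0)P_y].
\end{equation}
Then $1-C(y,u)=\frac16\sum_P\operatorname{tr}(\alpha_uP_0-P_y)^2$. It
vanishes exactly when $\alpha_u=\tau_y$, and we call such a pair a
\emph{recurrence}. Near a recurrence it grows quadratically in $u$, since
$H\ne0$. Also $C(y,u)\to0$ as $|y|\to\infty$, uniformly for $|u|\le t_0$. So
there are finitely many recurrences with $|u|\le t_0$, and $1-C$ is bounded
below away from them.

For a cube $Q\subset F_*\cap(F_*+y)$, let $\Pi$ and $\Pi'$ project onto the
restrictions to $Q$ of $\phi_\beta$ and of the translate of $\phi_{\beta'}$
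by $y$. We claim that with probability $1-o(1)$, for all $\beta,\beta',y,Q$
and $|u|\le t_0$,
\begin{equation}\label{eq:marker}
\begin{split}
 &|Q|\,[1-\delta_{\beta\beta'}C(y,u)]\ge\ell^{1/100}\\
 &\qquad\Longrightarrow\quad\|\alpha_u(\Pi)\Pi'\|\le v^{-20}.
\end{split}
\end{equation}

To prove this, take a grid of spacing $3D$ in $Q$, at distance $D$ from its
boundary. Bound $\Pi$ by the product of its one-site projectors on the grid,
and evolve each within its ball of radius $D$. Up to a negligible error,
$\|\alpha_u(\Pi)\Pi'\|^2$ is then at most a product of expectation values in
$[0,1]$, one per grid point. The factor at $x$ depends on $\phi_\beta$ at $x$
and on $\phi_{\beta'}$ within $D$ of $x-y$. It shares variables with at most
two other factors, so a third of the factors are mutually independent.

A random Bloch vector has mean zero and covariance $1/3$ times the identity.
Each factor therefore has mean $[1+\delta_{\beta\beta'}C(y,u)]/2$, up to a
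negligible error. The expected product is at most
$\exp(-c\ell^{1/100}/D^d)$ plus a negligible term. Markov's inequality and a
union bound prove the claim. A polynomial net in $u$ suffices, because the
norm is $O(v)$-Lipschitz in $u$. We fix frames with both properties.

\subsection{Output Subspaces}

The partial expectation over $F$ splits as
\begin{equation}
 \bra{\phi_\beta}H\ket{\phi_\beta}=H_{\rm out}+H_\beta,\qquad
 H_\beta=v\bra{\phi_\beta}M_h\ket{\phi_\beta}.
\end{equation}
Here $H_\beta$ acts on $B\setminus F$. The operator $H_{\rm out}$ acts
outside $B$ and does not depend on $\beta$, because the outer layer is fixed.
The local operator $\tilde H=H-H_{\rm out}$ satisfies
$\tilde H=vM_h+O(\ell^{d-1})$, $\|[H,\tilde H]\|=O(\ell^{d-1})$ and
$\|[\tilde H,G_i]\|=O(1)$.

Put $m=\lceil\ell^{d/2-1/4}\rceil$. For each $\beta=(i,j)$ we construct a
partial isometry $V_\beta$, with initial projector $P_i$, into the Hilbert
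space of $B\setminus F$. Then $J_\beta=\ket{\phi_\beta}\otimes V_\beta$ is an
operator on $B$. Uniformly in $\beta$, it will satisfy
\begin{equation}\label{eq:output}
\begin{gathered}
 \|(H_\beta-E_\beta)V_\beta\|\le m,\qquad E_\beta-j=O(\sqrt v),\\
 \|(M_k-z_{\beta,k})J_\beta\|=o(1),\qquad
 |z_\beta-\nu_i'(\mathbf c)|\le2r,
\end{gathered}
\end{equation}
for some number $E_\beta$ and vector $z_\beta$.

Tile $B\setminus F$ with cubes of a fixed side $\ell_0$, putting leftover
sites in $\ket0$. On every tile place the marginal of one member of the
family attached to $z_i$, and call the product $\varrho$. The mean $z_\beta$
of $\mathbf M$ in $\phi_\beta\otimes\varrho$ differs from that member's value
of $\mathbf c$ by $O(\kappa+1/\ell_0)+o(1)$. Fix $\kappa$ and $1/\ell_0$
small. By continuity, we can pick the member so that $H_\beta$ has mean
exactly $j$. Then $z_\beta$ is as required, and $\varrho$ has entropy at
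least $v[\hat s(z_i)+3\delta_i/2]$.

In $\varrho$, the variance of $H_\beta$ is $O(v)$, and the sparse positive
operator $Y=\bra{\phi_\beta}\sum_k(M_k-z_{\beta,k})^2\ket{\phi_\beta}$ has
mean $O(1/v)$. Let $I_l=\mathbf 1[l\le H_\beta<l+m]$. Let $I_l'\le I_l$ be
the spectral projector of $I_lYI_l$ for $[0,m^{-1/2}]$, taken within the
range of $I_l$. By Eq.~\eqref{eq:fejer},
\begin{equation*}
 \frac1m\sum_l(I_l-I_l')\le\sqrt m\,\big[Y+O(\ln m/m)\big],
\end{equation*}
which has mean $o(1)$. By Chebyshev's inequality, for a large constant $C$
the operator $m^{-1}\sum_{|l-j|\le C\sqrt v}I_l'$ has mean at least $1/2$. It
lies between $0$ and $1$.

The product state $\varrho$ has weight $1-o(1)$ on eigenvalues below
$\exp\{-v[\hat s(z_i)+4\delta_i/3]\}$, again by Chebyshev's inequality. The
trace of the operator above is thus at least
$\frac13\exp\{v[\hat s(z_i)+4\delta_i/3]\}$. By Eq.~\eqref{eq:rank}, one of
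these $I'_l$ has larger rank than $P_i$. Let $V_\beta$ map into its range and
put $E_\beta=l$. This gives Eq.~\eqref{eq:output}.

With $\chi_j=\chi_j(\tilde H)$, define
\begin{gather}
 K_\beta=J_\beta G_i\chi_j,\qquad S^0=\sum_\beta w_\beta K_\beta,\\
 w_\beta^2=\frac{\sigma_\beta}{\sqrt{2\pi}}
 \exp\frac{(E_\beta-j)^2}{2\sigma_\beta^2}=O(\sqrt v).\nonumber
\end{gather}
Up to $o(1)$, $G_i$ vanishes where $|\tilde H/v-e_i|\ge5r_i/2$. The values of
$j$ omitted from the labels therefore contribute $o(1)$, and
Eqs.~\eqref{eq:fejer} and \eqref{eq:partition} give
\begin{equation}\label{eq:kraus}
 \sum_\beta K_\beta^\dagger K_\beta=\Phi(\mathbf M)+o(1).
\end{equation}
With Eq.~\eqref{eq:marker} for the cross terms, $\|S^0\|^2=O(\sqrt v)$.

\subsection{Short-Time Overlaps}

Let $u_1=\ell^{1/100}/\sqrt v$ and $|u|\le u_1$. In this subsection $\approx$
denotes equality up to $O(\ell^{-1/10})$ in norm, and we drop the label from
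$\phi$ and $\sigma$. We first show that
\begin{equation}\label{eq:clt}
 \Psi(u):=\bra\phi e^{-iHu}\ket\phi\approx
 e^{-\sigma^2u^2/2}e^{-iu(H_{\rm out}+H_\beta)} .
\end{equation}
We use an operator form of Tikhomirov's proof of the central limit theorem
\cite{tikhomirov}.

Let $p_x$ project onto $\phi$ on the part of $F$ in the support of $\tau_xh$,
and put $\mathcal R=\sum_x(1-p_x)(\tau_xh)p_x$. Then $\bra\phi\mathcal R=0$
and $H\ket\phi=\ket\phi(H_{\rm out}+H_\beta)+\mathcal R\ket\phi$. Since
$\mathcal R$ is a sum of $O(v)$ local terms,
\begin{equation*}
 e^{-iHu}\mathcal R=\big(\mathcal R-iu[H,\mathcal R]+O(u^2v)\big)e^{-iHu}.
\end{equation*}
The terms of $[H,\mathcal R]$ deep in $F$ have total mean
$\sigma^2+O(\ell^{d-1})$ and fluctuation $O(\sqrt v)$ in $\phi$. The others
have total norm $O(\ell^{d-1})$. Therefore
\begin{align*}
 \Psi'={}&-i\Psi\,(H_{\rm out}+H_\beta)-u\sigma^2\Psi\\
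 &+O\big(u^2v+|u|\sqrt v+|u|\ell^{d-1}\big).
\end{align*}
Integrating from $\Psi(0)=1$ proves Eq.~\eqref{eq:clt}.

Let $A$ be a polynomial in block averages, evolved for a time of modulus at
most $t_0$. Then $A\ket\phi\approx\ket\phi\bra\phi A\ket\phi$. Indeed, after
Lieb--Robinson truncation, terms of an average with disjoint supports give
orthogonal errors, so each factor contributes $O(D^d/\sqrt v)$. Next,
$u_1m\approx0$ and $u_1^2\|[H,\tilde H]\|\approx0$. Equations
\eqref{eq:output} and \eqref{eq:clt} thus give
\begin{equation*}
 \alpha_u(J_\beta^\dagger)AJ_\beta\approx
 e^{-\sigma_\beta^2u^2/2}e^{iu(\tilde H-E_\beta)}J_\beta^\dagger AJ_\beta .
\end{equation*}
The operators $e^{iHu}$ and $e^{i\tilde Hu}$ commute with $G_i$ up to
$O(u_1)$. In column norm, $\alpha_u\chi_j\approx\chi_j$ by
Eq.~\eqref{eq:fejer}, and $e^{iu\tilde H}\chi_j\approx e^{iuj}\chi_j$.
Summing over labels with the column norm inequality, we obtain
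\begin{multline}\label{eq:short}
 \sum_\beta w_\beta^2\,\alpha_u(K_\beta^\dagger)AK_\beta
 =O(\sqrt v\,\ell^{-1/10})\\
 +\sum_\beta w_\beta^2e^{-\sigma_\beta^2u^2/2-iu(E_\beta-j)}
 K_\beta^\dagger AK_\beta .
\end{multline}
Over $|u|\le u_1$, the error integrates to $o(1)$. Each scalar coefficient
integrates to $1+o(1)$ by the choice of $w_\beta$, and its modulus integrates
to $O(1)$.

\subsection{Averaging in Time}

If there is no recurrence with $0<u\le t_0$, put $t_1=t_0$ and
$f(t)=\sqrt{2/t_0}\sin(\pi t/t_0)$. Otherwise let $(y_*,t_1)$ be the earliest
one and put $f=t_1^{-1/2}$. Define
\begin{equation}
 S=\int_0^{t_1}f(t)\,\alpha_t(S^0)\,dt .
\end{equation}
We truncate $S$ to distance $O(D)$ from $B$, which changes $S$ and $[H,S]$
negligibly.

\emph{Proof of (S4).} Expand $S^\dagger AS_y$ into terms
$\alpha_s(K_\beta^\dagger)A\,\tau_y\alpha_t(K_{\beta'})$. In either case of
(S4), there is a cube $Q\subset F_*\cap(F_*+y)$ at distance more than $D$
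from the support of $A$. It has $|Q|\ge c\ell^{d/2}$, and $|Q|\ge cv$ when
$y$ is bounded. Insert $\Pi$ and $\Pi'$, which fix the ranges of $K_\beta$
and $\tau_yK_{\beta'}$, and commute $\alpha_s\Pi$ through $A$. By
Eq.~\eqref{eq:marker}, the term has norm $O(v^{-20})\|A\|$ unless
$\beta=\beta'$ and $(y,s-t)$ is within $u_1$ of a recurrence.

For $y\ne0$, this exception requires $y=\pm y_*$ and $|s-t|\ge t_1-u_1$. That
region has area $O(u_1^2)$ and contributes $O(u_1^2\sqrt v)\|A\|=o(1)\|A\|$.
For all other $y$ we may take $\epsilon_y=v^{-10}$. This proves (S4).

For $y=0$ and sparse $A$, the same argument leaves only equal labels and
$|s-t|\le u_1$, up to $o(1)$. Since $f$ is Lipschitz on $[0,t_1]$,
Eq.~\eqref{eq:short} gives
\begin{equation}\label{eq:master}
 S^\dagger AS=\int_0^{t_1}\!f(t)^2\,
 \alpha_t\Big(\sum_\beta K_\beta^\dagger\,\alpha_{-t}(A)K_\beta\Big)dt+o(1)
\end{equation}
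for polynomials $A$ in block averages. The case $A=1$ shows that $S$ is
bounded, so the formula extends to continuous functions.

\emph{Proof of (S1).} Take $A=1$ and use Eq.~\eqref{eq:kraus}. If
$\nu(b)\ge\lambda/2$, then $\nu(\alpha_t\mathbf c)\in\mathcal Z$ for all
$|t|\le t_0$. Hence
$1\ge\Phi(\nu(\alpha_t\mathbf c))\ge1-2(1-\nu(b)/\lambda)$ for all $\nu$, and
the classical calculus applies.

\emph{Proof of (S2).} Let $c_k$ approximate $\alpha_{-t}b$. Since $\nu_i'$ is
low, $z_{\beta,k}<0.3\lambda$ for every label. In the classical calculus,
$\theta(\alpha_{-t}X_b)$ vanishes where $M_k\le0.49\lambda$. Thus
$\|\theta(\alpha_{-t}X_b)J_\beta\|=o(1)$ by Eq.~\eqref{eq:output}. Now take
$A=\theta(X_b)^2$ in Eq.~\eqref{eq:master}.

\emph{Proof of (S3).} Apply Eq.~\eqref{eq:master} to $1$, $M_q$ and $M_q^2$.
It bounds $\|[M_q,S]\|$, up to $o(1)$, by the largest column norm of
$([\alpha_{-t}M_q,K_\beta])_\beta$. By assumption (a), replacing
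$\alpha_{-t}M_q$ by $M_q$ costs $2\gamma+o(1)$. The column norm of
$([M_q,\chi_j])_j$ is $o(1)$. On the range of $J_\beta$, $M_q$ equals the $q$
component of $z_\beta$ up to $o(1)$. On the support of $G_i$, it differs from
that value by at most $\gamma+4r\le2\gamma$. With Eq.~\eqref{eq:kraus}, the
total is $4\gamma+o(1)$.

\emph{Proof of (S5).} If there is a recurrence, $i[H,S]$ is a multiple of
$\tau_{y_*}S^0-S^0$, whose expectation vanishes in every $\nu$. Otherwise
$i[H,S]=-\int f'(t)\alpha_t(S^0)\,dt$. The proofs of (S4) and
Eq.~\eqref{eq:master} apply with $f'$ in place of $f$, and
$\int f'^2=(\pi/t_0)^2$. Equation \eqref{eq:sqrt} gives (S5).
\hfill$\square$

\end{document}
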